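\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sH}{\mathsf H}

\begin{document}

\title{\bf Quadratic life span of doubly periodic\\ gravity-capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study gravity-capillary water waves on a three-dimensional fluid whose free surface has periods $2\pi$ and $2\pi L$. Let $L$ lie outside a fixed set of Hausdorff dimension zero; for instance $L=\pi$. We prove that, for \emph{all} values of gravity, surface tension and depth, a datum of size $\e$ in a high Sobolev space produces a solution of size $O(\e)$, in the same space, for times of order $\e^{-2}$. In three dimensions this life span was known for almost every surface tension, on the square torus in infinite depth. We allow exact and arbitrarily sharp three-wave resonances. We show that they are too isolated to carry energy across scales, by constructing a Sobolev weight that all of them conserve.
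\end{abstract}

\section{Introduction and main results}

Let $\T^2_L:=(\R/2\pi\Z)\times(\R/2\pi L\Z)$. An ideal irrotational fluid of depth $h\in(0,+\infty]$ fills the region $\{x\in\T^2_L,\ -h<y<\eta(t,x)\}$. It is subject to gravity $g\ge0$ and surface tension $\kappa>0$. If $\psi$ is the trace of the velocity potential on the free surface and $G(\eta)$ is the Dirichlet-Neumann operator, the equations of motion \cite{Zak,CS} are
\begin{equation}\label{WW}
\left\{\begin{aligned}
\pa_t\eta&=G(\eta)\psi,\\
\pa_t\psi&=-g\eta-\frac{|\nabla\psi|^2}{2}+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}
+\kappa\,{\rm div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}} .
\end{aligned}\right.
\end{equation}
They take the form $\pa_t\eta=\nabla_\psi H$, $\pa_t\psi=-\nabla_\eta H$ with
$$
H=\int_{\T^2_L}\Big(\tfrac12\psi\, G(\eta)\psi+\tfrac g2\eta^2+\kappa\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big)dx ,
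$$
where $dx$ has total mass one. We take $\eta$ of zero average and $\psi$ modulo constants, and work in $\mathcal Y^s:=H_0^{s+\frac14}\times\dot H^{s-\frac14}$. The linear frequencies are
$$
\Omega(k)=\sqrt{|k|\tanh(h|k|)(g+\kappa|k|^2)},\qquad k\in\Gamma:=(\Z\times L^{-1}\Z)\setminus\{0\}.
$$

Local theory gives a life span of order $\e^{-1}$ for data of size $\e$. The first obstacle to a longer one is formed by the solutions, exact or approximate, of
\begin{equation}\label{3w}
k_1=k_2+k_3,\qquad \Omega(k_1)=\Omega(k_2)+\Omega(k_3).
\end{equation}
For waves independent of $x_2$, Berti, Feola and Franzoi \cite{BFF} reached the time $\e^{-2}$ for all $(\kappa,g,h)$. In that setting \eqref{3w} has finitely many solutions and the other phases are bounded away from zero. With two horizontal variables, instead, \eqref{3w} defines an unbounded hypersurface in $(k_2,k_3)$, and there are small divisors at every scale. Ionescu-Pusateri \cite{IP} and Feola-Montalto-Murgante \cite{FMM} control them by discarding a null set of parameters, which contains all the resonant ones. Our purpose is to extend the theorem of \cite{BFF} to three-dimensional fluids while keeping its whole range of $(\kappa,g,h)$.

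\medskip\noindent{\it Main results.}
Set $\lambda:=L^{-2}$ and $\beta:=g/\kappa$. Let $\mathcal Z(\mathtt H)$ be the set of nonzero polynomials in $\Z[X]$ of degree at most $144$ and height (largest modulus of a coefficient) at most $\mathtt H$.

\begin{definition}\label{def:dio}
A real number $x$ is \emph{Diophantine} if there are $c,\tau_0>0$ such that $|P(x)|\ge c\mathtt H^{-\tau_0}$ for all $\mathtt H\geq 1$ and $P\in\mathcal Z(\mathtt H)$. A pair $(x,y)$ is \emph{Diophantine} if there are $c,\tau_0>0$ such that $|P_1(x)|+|P_2(y)|\ge c\mathtt H^{-\tau_0}$ for all $\mathtt H\ge1$ and $P_1,P_2\in\mathcal Z(\mathtt H)$.
\end{definition}

A pair is Diophantine as soon as one of its entries is. The remaining pairs form a set of Hausdorff dimension zero in the plane. Indeed, for every $\tau_0$ and infinitely many integers $\mathtt H$, such a pair lies in one of $O(\mathtt H^{290})$ squares of side $2\mathtt H^{-\tau_0/144}$. In the same way, the non-Diophantine numbers have dimension zero. Algebraic numbers of degree above $144$ are Diophantine, and so are the nonzero integer powers of $\pi$ and $e$, which are not $U$-numbers (see \cite[Chapter 3]{Bug}).

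We assume one of the following conditions, none of which involves the depth:
\begin{itemize}
\item[(A)] the pair $(\lambda,\beta)$ is Diophantine;
\item[(B)] $\lambda$ and $\beta$ are algebraic, and $\beta\notin\Q(\lambda)$;
\item[(C)] $\lambda$ is rational and $\beta=0$.
\end{itemize}

\begin{theorem}{\bf (Energy estimate)}\label{thm:EE}
Let $\kappa>0$, $g\ge0$, $h\in(0,+\infty]$ and assume {\rm (A)}, {\rm (B)} or {\rm (C)}. There is $s_0$ such that, for every $s\ge s_0$, there are $\delta_0,C>0$ with the following property. If $(\eta,\psi)\in C^0([0,T];\mathcal Y^s)$ solves \eqref{WW} and its norm never exceeds $\delta\le\delta_0$, then
\begin{equation}\label{EE}
\|(\eta,\psi)(t)\|_{\mathcal Y^s}^2\le C\big(\|(\eta,\psi)(0)\|_{\mathcal Y^s}^2+\delta^{9/4}+\delta^4t\big),\qquad 0\le t\le T .
\end{equation}
\end{theorem}

\begin{theorem}{\bf (Quadratic life span)}\label{thm:main}
Under the same assumptions, for every $s\ge s_0$ there are $\e_0,c,C>0$ such that any datum with $\|(\eta_0,\psi_0)\|_{\mathcal Y^s}\le\e\le\e_0$ generates a unique solution $(\eta,\psi)\in C^0([-c\e^{-2},c\e^{-2}];\mathcal Y^s)$ of \eqref{WW}, and
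$$
\sup_{|t|\le c\e^{-2}}\|(\eta,\psi)(t)\|_{\mathcal Y^s}\le C\e .
$$
In particular, if $L^{-2}$ is Diophantine, this holds for {\rm all} $\kappa>0$, $g\ge0$, $h\in(0,+\infty]$, with $s_0$ depending only on $L$.
\end{theorem}

Taking $L=\pi$ and data independent of $x_2$ gives back \cite[Theorem 1.2]{BFF}. The parameters covered include genuinely three-dimensional resonances. For example, in infinite depth the vectors $k_2=(m,n/L)$, $k_3=(m,-n/L)$ solve \eqref{3w} when
$$
\beta=\frac{|k_1|^3-4|k_2|^3}{4|k_2|-|k_1|},
$$
and this number is positive if $|n/m|$ is small. On the square torus the theorem applies, at any depth, when $\beta$ is Diophantine, algebraic irrational, or zero.

One would like to drop (A)--(C) altogether, and we do not achieve this. The pairs $(\lambda,\beta)$ left open form a set of Hausdorff dimension zero, whereas a single resonance \eqref{3w} holds along a curve. They include the square torus with positive rational $\beta$. The hypothesis is used only in Proposition \ref{prop:thick}.

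The proof rests on the following points.

\smallskip
1. Call a triad exceptional if its phase is smaller than a large negative power of its size. Exceptional triads with one very short vector do not share their long vectors, by convexity (Lemma \ref{lem:thin}). This holds for all parameters.

2. The other exceptional triads are insensitive to the depth, and each defines an algebraic curve passing very close to $(\lambda,\beta)$. We prove that the curve determines the triad (Lemma \ref{lem:rigid}). Distinct curves meet at algebraic points, so under (A) there is at most one such triad, up to reflections, with size between $N$ and $N^{20}$.

3. As a consequence, the equations $w(k_1)=w(k_2)+w(k_3)$, imposed on all exceptional triads, can be solved by a weight with Sobolev growth (Proposition \ref{prop:weight}). A formal Birkhoff normal form turns $\sum w(k)|u_k|^2$ into an almost conserved quantity controlling the modes $|k|\le\delta^{-1}$.

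4. The modes $|k|\ge\delta^{-1}$ are controlled by the Hessian of $H$, evaluated on time derivatives of the solution. This requires only the analyticity of $H$ and its cubic term. No paradifferential calculus is used.

\medskip\noindent{\it Literature.}
For the local Cauchy theory we refer to \cite{ABZ,Lan}.

\smallskip\noindent{\it One horizontal variable.} The time $\e^{-2}$ was obtained for pure capillary waves in \cite{IT} and for all parameters in \cite{BFF}. For almost every surface tension the solutions are almost global, by Berti-Delort \cite{BD} and Berti-Maspero-Murgante \cite{BMM}. From \cite{BFF} we take the idea of bounding finitely many resonant modes by the energy.

\smallskip\noindent{\it Two horizontal variables.} For $L=1$, $h=+\infty$ and almost every parameter, the time $\e^{-5/3+}$ is due to \cite{IP}. It exploits a cancellation in the cubic terms, also used in \cite{DIPP}, of which \eqref{null} is a version. The closest work to ours is \cite{FMM}, which reaches $\e^{-2}$ in the same setting. It also propagates higher norms that need not be small, a point we do not address. The splitting at frequency $\e^{-1}$, and the use below it of a quasi-resonant normal form on clusters in the sense of Bourgain \cite{Bou}, come from \cite{FMM}. Related methods for other equations on irrational tori are in \cite{FM,BFM}. The argument for case (C) is due to Kartashova, see \cite{Kar}.

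\section{Functional setting and multilinear estimates}

After rescaling $t$ and $\psi$ we have $\kappa=1$, $g=\beta$. Implicit constants may depend on $L,\beta,h,s$, but not on $\delta$. We also regard $\Omega$ as a function of $r=|k|\ge\min(1,L^{-1})$. Then
\begin{equation}\label{Om}
\Omega(r)\sim r^{3/2},\qquad \Omega'(r)\sim r^{1/2},\qquad \Omega(r)=r^{3/2}+O(r^{-1/2}),
\end{equation}
and the expansion may be differentiated. With $G_0:=|D|\tanh(h|D|)$ and $\Lambda:=G_0^{1/4}(g+|D|^2)^{-1/4}$, set
$$
u:=\tfrac1{\sqrt2}(\Lambda\psi+\ii\Lambda^{-1}\eta)=\sum_{k\in\Gamma}u_ke^{\ii k\cdot x},\qquad
\|u\|_s^2:=\sum_{k\in\Gamma}|k|^{2s}|u_k|^2 .
$$
This norm of $\dot H^s$ is equivalent to $\|(\eta,\psi)\|_{\mathcal Y^s}$. We treat $\dot H^s$ as a real space. With the gradient taken for $\langle u,v\rangle:=2\,{\rm Re}\sum u_k\overline{v_k}$, system \eqref{WW} reads
\begin{equation}\label{eq:u}
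\pa_tu=X(u):=\ii\nabla H(u).
\end{equation}

\begin{lemma}{\bf (The vector field)}\label{lem:X}
Let $\rho\ge3$. Then $X$ is real analytic from a neighbourhood of $0$ in $\dot H^\rho$ to $\dot H^{\rho-3/2}$. For $\|u\|_\rho$ small, $j\ge1$ and $\frac32-\rho\le r\le\rho$,
\begin{equation}\label{dX}
\|d^jX(u)[a_1,\dots,a_{j-1},b]\|_{r-\frac32}\lesssim_{j,\rho}\|a_1\|_\rho\cdots\|a_{j-1}\|_\rho\,\|b\|_r .
\end{equation}
\end{lemma}

\begin{proof}
For the first claim it is enough that $\eta\mapsto G(\eta)$ be analytic near $0$ from $H^r$ to $\mathcal L(H^r,H^{r-1})$ for every $r>2$. We recall the classical argument. Flatten the domain by $y=z+\zeta(x,z)$, where $\zeta$ is $e^{z|D|}\eta$ cut off to a neighbourhood of $z=0$. The potential then solves ${\rm div}\big((I-\mathsf M)\nabla\phi\big)=0$, where $\mathsf M$ is an analytic function of $\nabla_{x,z}\zeta$ vanishing at $0$, and $G(\eta)\psi=e_z\cdot(I-\mathsf M)\nabla\phi|_{z=0}$.

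The space $\mathcal X:=C_b((-h,0];H^{r-1})\cap L^2((-h,0);H^{r-1/2})$ is a Banach algebra. If $\phi_0$ is the flat harmonic extension of $\psi$, the maps $\eta\mapsto\nabla\zeta$ and $\psi\mapsto\nabla\phi_0$ are bounded from $H^r$ to $\mathcal X$. Let $\mathsf PF:=\nabla\varphi$, where $\Delta\varphi={\rm div}F$, $\varphi|_{z=0}=0$, and $\nabla\varphi-F$ has no flux through the bottom. On the $k$-th Fourier coefficient, $\mathsf P$ is the sum of $F\mapsto(F\cdot e_z)e_z$ and an integral operator with kernel $O(|k|e^{-|k||z-z'|})$. By the Young and Cauchy-Schwarz inequalities it is bounded on $\mathcal X$. Hence $\nabla\phi=(I-\mathsf P\mathsf M)^{-1}\nabla\phi_0$ is analytic in $\eta$.

Analyticity gives \eqref{dX} for $r=\rho$. The operator $b\mapsto-\ii\, d^jX(u)[a_1,\dots,a_{j-1},b]$ is symmetric, since it represents $d^{j+1}H(u)$. Duality gives the case $r=\frac32-\rho$, and interpolation gives the others.
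\end{proof}

Since \eqref{dX} holds for all $j$, each $d^jX(u)$ depends smoothly on $u\in\dot H^\rho$ in the corresponding multilinear norm.

\medskip\noindent{\bf Polynomials.}
Write $u_k^+:=u_k$ and $u_k^-:=\overline{u_k}$. An index of degree $q$ is a tuple $\bk=(k_i,\sigma_i)_{i\le q}$ with $k_i\in\Gamma$, $\sigma_i=\pm$ and $\sum\sigma_ik_i=0$. Let $N_1\ge N_2\ge\dots$ be the ordered moduli $|k_i|$, so that $N_1\sim N_2$. For $w:\Gamma\to\R$ put
$$
u^\bk:=\prod_i u_{k_i}^{\sigma_i},\qquad [w](\bk):=\sum_i\sigma_iw(k_i),\qquad Q_w(u):=\sum_kw(k)|u_k|^2 .
$$
As in \cite{BDGS}, for $q\ge3$ and $m\ge0$ we let $\cP^m_q$ be the class of real-valued polynomials $F=\sum F_\bk u^\bk$ of degree $q$ with symmetric coefficients such that
$$
|F_\bk|\lesssim N_1^mN_3^\nu .
$$
Here and below \emph{$\nu$ denotes exponents that do not depend on $s$}, although $m$ may. Finitely many of them occur, and $s$ is taken large with respect to all of them. We write $F\in\alpha\cP_q^m$ if the bound holds with an additional factor $\alpha$. The Poisson bracket is $\{F,F'\}:=dF[\ii\nabla F']$, so that
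\begin{equation}\label{brQ}
\{F,Q_w\}=\sum\ii[w](\bk)F_\bk u^\bk .
\end{equation}

\begin{lemma}\label{lem:poly}
$(i)$ If $F\in\cP_q^{2s}$, then $|F(u)|\lesssim\|u\|_s^q$. If $F\in\cP_q^{2s-3/2}$, then $|dF(u)[Y]|\lesssim\|u\|_s^{q-1}\|Y\|_{s-3/2}$, and the chain rule applies to $F$ along solutions in $C^0\dot H^s$.

$(ii)$ If $F\in\cP_q^m$ and $F'\in\cP_{q'}^{m'}$, then $\{F,F'\}\in\cP_{q+q'-2}^{m+m'}$.
\end{lemma}

\begin{proof}
$(i)$ In the associated multilinear form, share the power of $N_1\sim N_2$ between the two highest modes. Estimate these in $\ell^2$ and the others in $\ell^1$, using $s>\nu+3$.

$(ii)$ A coefficient of the bracket is a finite sum of products $F_\bk F'_{\bk'}$, in which one wave vector $k$ is contracted. By the momentum condition, each of $\bk,\bk'$ has an uncontracted vector of modulus $\gtrsim|k|$. Hence the numbers $N_1$ and $N_3$ of $\bk$ and of $\bk'$ are bounded by a constant times those of the resulting index.
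\end{proof}

Let $H^{(q)}$ be the homogeneous part of $H$ of degree $q$. Then $H^{(2)}=Q_\Omega$, and by Lemma \ref{lem:X}
\begin{equation}\label{tail}
X_{\ge q}:=X-\sum_{j<q}\ii\nabla H^{(j)}\quad\text{satisfies}\quad\|X_{\ge q}(u)\|_{s-\frac32}\lesssim\|u\|_s^{q-1}.
\end{equation}

\begin{lemma}{\bf (The Hamiltonian)}\label{lem:H}
We have $H^{(q)}\in\cP_q^{3/2}$ for $q\ge4$. Moreover $H^{(3)}\in\cP_3^1$ and
\begin{equation}\label{null}
|H^{(3)}_\bk|\lesssim N_1^{1/2}N_3^\nu\big(1+|[\Omega](\bk)|\big).
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from translation invariance and from \eqref{dX} with $u=0$, $\rho=3$, $r=3/4$. Next, $H^{(3)}=\frac12\int\eta\,(|\nabla\psi|^2-(G_0\psi)^2)\,dx$. With $\xi_i:=\sigma_ik_i$, the coefficient $H^{(3)}_\bk$ is thus a constant times
$$
\sum_{j=1}^3\sigma_j\big(\xi_i\cdot\xi_l+G_0(k_i)G_0(k_l)\big)\frac{\Lambda(k_j)}{\Lambda(k_i)\Lambda(k_l)},\qquad\{i,j,l\}=\{1,2,3\}.
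$$
Let $|k_i|=N_i$. The term $j=3$ is $O(N_1^{1/2}N_3^2)$, because $2(\xi_1\cdot\xi_2+N_1N_2)=N_3^2-(N_1-N_2)^2$ and $G_0(k)-|k|$ decays exponentially. Since $\Lambda(k_1)/\Lambda(k_2)=1+O(N_3/N_1)$, the other two terms add up to
$$
\Lambda(k_3)^{-1}\Big((\sigma_2-\sigma_1)\,\xi_1\cdot\xi_3+(\sigma_1+\sigma_2)G_0(k_1)G_0(k_3)+O(N_3^2)\Big).
$$
So $H^{(3)}\in\cP_3^1$. If $\sigma_1=\sigma_2$, then \eqref{null} follows from $N_1^{3/2}\lesssim|[\Omega](\bk)|$. If $\sigma_1=-\sigma_2$, it follows from
$$
2|\xi_1\cdot\xi_3|=|N_2^2-N_1^2-N_3^2|\lesssim N_1^{1/2}|\Omega(k_1)-\Omega(k_2)|+N_3^2
$$
and $|\Omega(k_1)-\Omega(k_2)|\le|[\Omega](\bk)|+\Omega(k_3)$.
\end{proof}

\section{Energy estimate for the high frequencies}

In this section and in Section \ref{sec:BNF}, $u\in C^0([0,T];\dot H^s)$ solves \eqref{eq:u} and $\|u(t)\|_s\le\delta\ll1$. The following statement holds for all $L,\beta,h$.

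\begin{proposition}{\bf (High frequencies)}\label{prop:high}
There are a function $E_{\rm high}(t)$ and a weight $0\le \mathsf m(k)\lesssim|k|^{2s}$, with $\mathsf m(k)\gtrsim|k|^{2s}$ for $|k|\ge\delta^{-1}$, such that
$$
|E_{\rm high}(t)-Q_{\mathsf m}(u(t))|\lesssim\delta^3,\qquad|E_{\rm high}(t)-E_{\rm high}(0)|\lesssim\delta^4t .
$$
\end{proposition}

\begin{proof}
Let $\sH^a:=\dot H^{\frac34+\frac32a}$, with norm $|\cdot|_a$. Write $\dot H^s=\sH^{n+\theta}$ with $n$ an integer and $|\theta|\le\frac12$. Put
$$
A(t):=dX(u(t)),\qquad A_0:=\ii\Omega(D),\qquad S:=-\ii A .
$$
The operator $S$ is symmetric. By \eqref{dX}, in $\mathcal L(\sH^{a+1},\sH^a)$ with $|a|\le3$,
\begin{equation}\label{A}
A=A_0+O(\delta),\qquad\dot A=d^2X(0)[A_0u,\cdot\,]+O(\delta^2)=O(\delta).
\end{equation}

\noindent{\bf Step 1. Time derivatives.}
The function $\pa_t^{j+1}u=\pa_t^jX(u)$ is a combination of the terms $d^lX(u)[\pa_t^{j_1}u,\dots,\pa_t^{j_l}u]$ with $1\le j_1\le\dots\le j_l$ and $\sum j_i=j$. All the $j_i$ but the last are at most $j/2$. So for $j\le n$ we may apply \eqref{dX} with $\rho=s-\frac34j$ and $r=s-\frac32j$. By induction,
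$$
\pa_t^ju\in C^0\sH^{n+\theta-j},\qquad|\pa_t^ju-A_0^ju|_{n+\theta-j}\lesssim\delta^2\qquad(j\le n+1).
$$
When $j=n$ and $l\ge2$ we have $j_l\le n-1$, so the last argument lies in $\sH^{\theta+1}$. Thus $v:=\pa_t^nu\in C^0\sH^\theta\cap C^1\sH^{\theta-1}$ solves $\pa_tv=Av+f$ with
\begin{equation}\label{f}
f=\frac12\sum_{j=1}^{n-1}\binom nj d^2X(0)[A_0^ju,A_0^{n-j}u]+O(\delta^3)\quad\text{in }\sH^\theta .
\end{equation}

\noindent{\bf Step 2. Localization by resolvents.}
Let $\mu$ run over the numbers $2^j\delta^{-3/2}$, $j\ge0$. By \eqref{A} and a Neumann series, $R_\mu:=(\mu+A)^{-1}$ exists and
\begin{equation}\label{res}
|R_\mu z|_{a+1}+\mu|R_\mu z|_a\lesssim|z|_a,\qquad |a|\le 3.
\end{equation}
Put $\Psi_\mu:=2\mu R_{2\mu}-\mu R_\mu$, and use a superscript $0$ when $A$ is replaced by $A_0$. The symbol of $\Psi^0_\mu$ is $\ii\mu\Omega(\mu+\ii\Omega)^{-1}(2\mu+\ii\Omega)^{-1}$. Its modulus is comparable to $\varphi_\mu(\Omega)$, where $\varphi_\mu(x):=\min(x/\mu,\mu/x)$.

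Say that a family of operators $K_\mu$ has \emph{size} $\alpha$ if
$$
|K_\mu z|_0\lesssim\alpha\min(\mu^{-1}|z|_1,\ \mu|z|_{-1}).
$$
Decomposing $z$ dyadically and applying Schur's test, we then get
\begin{equation}\label{sq}
\sum_\mu\mu^{2\theta}|K_\mu z|_0^2\lesssim\alpha^2|z|_\theta^2 .
\end{equation}
If $V$ is $O(\alpha)$ in $\mathcal L(\sH^{a+1},\sH^a)$ for $a=0,-1$, then $\mu R_\mu VR_\mu$ has size $\alpha$ by \eqref{res}. The same holds with $R_\mu^0$ in place of either resolvent. We combine this with the identities
$$
R_\mu-R^0_\mu=-R^0_\mu(A-A_0)R_\mu,\qquad \dot R_\mu=-R_\mu\dot AR_\mu .
$$
It follows that $\Psi_\mu$ has size $1$, and that $\Psi_\mu-\Psi_\mu^0$ and $\dot\Psi_\mu$ have size $\delta$. Moreover, replacing the resolvents and $\dot A$ by their leading terms changes $\dot\Psi_\mu$ by a family of size $\delta^2$.

Set $v_\mu:=\Psi_\mu v$ and
$$
E:=\frac12\sum_\mu\mu^{2\theta}\langle Sv_\mu,v_\mu\rangle,\qquad
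\mathsf m(k):=\Omega(k)^{2n+1}\sum_\mu\mu^{2\theta}|\Psi^0_\mu(k)|^2 .
$$
The weight $\mathsf m$ has the stated bounds, and $E=Q_{\mathsf m}(u)+O(\delta^3)$ by \eqref{sq}.

\smallskip\noindent{\bf Step 3. The derivative of $E$.}
We have $v_\mu\in C^0\dot H^{3/2}\cap C^1L^2$ and $\pa_tv_\mu=Av_\mu+\Psi_\mu f+\dot\Psi_\mu v$. Since $\langle Sv_\mu,Av_\mu\rangle=\langle Sv_\mu,\ii Sv_\mu\rangle=0$,
$$
\dot E=\sum_\mu\mu^{2\theta}\Big(\tfrac12\langle\dot Sv_\mu,v_\mu\rangle+\langle Sv_\mu,\Psi_\mu f\rangle+\langle Sv_\mu,\dot\Psi_\mu v\rangle\Big)
$$
in integrated form. Replace every factor by its leading term in $u$. By \eqref{A}, \eqref{f} and \eqref{sq} we obtain $\dot E=B(u)+O(\delta^4)$, with $B$ cubic.

Each term of $B$ is $d^3H(0)$ evaluated on three Fourier multipliers applied to $u$. Hence $|B_\bk|$ is bounded by a constant times $|H^{(3)}_\bk|\sum_\mu\mu^{2\theta}p_\mu$, where $p_\mu$ is a sum of the quantities
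$$
z(xy)^n\varphi_\mu(x)\varphi_\mu(y),\qquad x^{n+1}y^jz^{n-j}\varphi_\mu(x)^2,\qquad
\frac{\mu\,x^{n+1}y^nz\,\varphi_\mu(x)}{(\mu+x)(\mu+y)} .
$$
Here $1\le j\le n-1$, and $(x,y,z)$ runs over the orderings of the three numbers $\Omega(k_i)$. After division by $xyz$, each quantity is nondecreasing in each variable. Evaluating at $x=y=z=\omega:=\Omega(N_1)$ gives $p_\mu\lesssim N_3^{3/2}\omega^{2n}\varphi_\mu(\omega)^2$. Since $\mu\ge\delta^{-3/2}$ and $|\theta|\le\frac12$,
$$
\sum_\mu\mu^{2\theta}\varphi_\mu(\omega)^2\lesssim\omega^{2\theta}\min(1,\delta^{3/2}\omega).
$$
We conclude that
\begin{equation}\label{B}
|B_\bk|\lesssim|H_\bk^{(3)}|\,N_1^{2s-\frac32}N_3^{\frac32}\min(1,\delta N_1).
\end{equation}

\noindent{\bf Step 4. A cubic correction.}
Split $B=B'+B''$, where $B''$ collects the indices with $N_1\le\delta^{-2}$ and $|[\Omega](\bk)|>1$. Then $B'\in\delta\cP_3^{2s}$. To see this, insert in \eqref{B} the bound $H^{(3)}\in\cP^1_3$ when $N_1>\delta^{-2}$, and \eqref{null} when $|[\Omega](\bk)|\le1$.

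Let $F_\bk:=B''_\bk/(\ii[\Omega](\bk))$. By \eqref{null} and \eqref{B}, $F\in\cP_3^{2s-1}$. Because $N_1\le\delta^{-2}$ on its support, also $F\in\delta^{-1}\cP_3^{2s-3/2}$. Lemma \ref{lem:poly} and \eqref{tail} give
$$
\frac{d}{dt}F(u)=B''(u)+\{F,H^{(3)}\}(u)+dF(u)[X_{\ge4}(u)]=B''(u)+O(\delta^4).
$$
The function $E_{\rm high}:=E-F(u)$ has the required properties.
\end{proof}

\section{Three-wave interactions}

A \emph{triad} is a triple $\bT=(k_1,k_2,k_3)\in\Gamma^3$ with $k_1=k_2+k_3$ and $|k_1|\ge|k_2|\ge|k_3|$. Its \emph{size} is $N:=|k_1|$. It is \emph{exceptional} if
$$
N\ge N_0,\qquad|\Omega(k_1)-\Omega(k_2)-\Omega(k_3)|\le N^{-\tau}.
$$
The exponent $\tau>25$ is fixed in Proposition \ref{prop:thick}, and $N_0$ is large in terms of $\tau,L,\beta,h$. An exceptional triad satisfies $N/2\le|k_2|<N$ and $|k_3|\le\frac23N$. We call it \emph{thin} if $|k_3|\le N^{1/10}$, and \emph{thick} otherwise.

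We write $k\simeq k'$ if the components of $k$ and $k'$ agree up to sign. Two triads are \emph{equivalent} if their vectors agree up to $\simeq$ and up to exchanging the last two. All the notions below are invariant under the reflections in the two axes.

\subsection{Clusters and thin triads}

Two distinct points $k,k'\in\Gamma$ are \emph{linked} if, with $N=\max(|k|,|k'|)$,
$$
|k-k'|\le2N^{1/10},\qquad|\Omega(k)-\Omega(k')|\le2N^{1/4}.
$$
The connected components of this graph are the \emph{clusters}.

\begin{lemma}{\bf (Clusters)}\label{lem:cl}
If $|k|=N$ is large, the cluster of $k$ lies on a line and has diameter $O(N^{3/4})$. If it has more than one point and $e$ is a unit vector along the line, its points satisfy $|k'\cdot e|\lesssim N^{3/4}$.
\end{lemma}

\begin{proof}
If $k$ and $k+l$ are linked, \eqref{Om} gives $\big||k+l|^2-|k|^2\big|\lesssim N^{3/4}$, and so $|k\cdot l|\lesssim N^{3/4}$. If $k+l'$ is also linked to $k$, then
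$$
|k|\,|\det(l,l')|\le|k\cdot l|\,|l'|+|k\cdot l'|\,|l|\lesssim N^{17/20}.
$$
As $\det(l,l')\in L^{-1}\Z$, the two links are parallel. Therefore a path of links from $k$ stays on one line, and satisfies $|k'\cdot e|\lesssim N^{3/4}$, as long as $N/2\le|k'|\le2N$. It then stays within $O(N^{3/4})$ of $k$, so it never leaves that annulus.
\end{proof}

\begin{lemma}{\bf (Thin triads)}\label{lem:thin}
Let $\bT,\bT'$ be exceptional triads with $|k_3|\le2|k_1|^{1/10}$ and $|k_3'|\le2|k_1'|^{1/10}$. If $\{k_1,k_2\}$ meets $\{k_1',k_2'\}$, then $\bT=\bT'$.
\end{lemma}

\begin{proof}
Both pairs are linked, since $\Omega(k_3),\Omega(k_3')\lesssim N^{3/20}$. By Lemma \ref{lem:cl} they lie on a segment $p+te$ with $p\perp e$, $|p|\sim N$, $|t|\lesssim N^{3/4}$. There the function $t\mapsto\Omega(p+te)$ has second derivative $\sim N^{-1/2}$.

Suppose $\bT\ne\bT'$. The pairs give two distinct chords of this function with a common endpoint. The difference $d$ of their slopes therefore satisfies $N^{-1/2}\lesssim|d|\lesssim N^{-2/5}$. Let $c(r):=\Omega(r)/r\gtrsim1$, $r:=|k_3|$ and $r':=|k_3'|$. Up to $O(N^{-\tau})$, the slopes are $\pm c(r)$ and $\pm c(r')$. So the signs agree and
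\begin{equation}\label{cc}
0<|c(r)-c(r')|\lesssim N^{-2/5}.
\end{equation}
As $k_3$ and $k_3'$ are parallel lattice vectors of different lengths, $|r-r'|\gtrsim1$.

By \eqref{Om} there is $R$ such that $c'(r)\gtrsim r^{-1/2}$ for $r\ge R$. If $r,r'\ge R$, then $|c(r)-c(r')|\gtrsim N^{-1/20}$, against \eqref{cc}. Otherwise \eqref{cc} and $c(+\infty)=+\infty$ confine $r$ and $r'$ to a fixed finite set, and \eqref{cc} again fails for large $N$.
\end{proof}

\subsection{Thick triads}

\begin{proposition}{\bf (Thick triads)}\label{prop:thick}
Assume {\rm (A)}, {\rm (B)} or {\rm (C)}. There are $\tau$ and $N_0$ such that any two thick triads of sizes $N\le N'\le N^{20}$ are equivalent. In case {\rm (A)}, $\tau$ depends only on $\tau_0$.
\end{proposition}

Let $\bT$ be thick, with $k_j=(m_j,n_j/L)$. Its vectors are not collinear. Otherwise $|k_1|=|k_2|+|k_3|$, and the phase would be large by \eqref{Om}. We let $(\lambda,\beta)$ vary, calling the variables $(t,b)$, and put
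$$
r_j(t):=\sqrt{m_j^2+tn_j^2},\qquad f_j:=r_j^3+br_j,\qquad\phi_\bT(t,b):=\sqrt{f_1}-\sqrt{f_2}-\sqrt{f_3}.
$$
Since $|k_3|>N^{1/10}$, the factors $\tanh(h|k_j|)$ differ from $1$ by less than any power of $N^{-1}$. Thus
\begin{equation}\label{deep}
|\phi_\bT(\lambda,\beta)|\le2N^{-\tau}.
\end{equation}
For $|b-\beta|\le1$ the function $r/(r^2+b)$ is decreasing for large $r$, whence
$$
-\pa_b\phi_\bT(\lambda,b)\ge\tfrac12\sqrt{r_3/(r_3^2+b)}\gtrsim N^{-1/2}.
$$
So there is a unique real analytic germ $b_\bT(t)$ at $t=\lambda$ such that
\begin{equation}\label{germ}
\phi_\bT(t,b_\bT(t))=0,\qquad|b_\bT(\lambda)-\beta|\lesssim N^{1/2-\tau}.
\end{equation}

Introduce the quadratic form
$$
\fq(x):=x_1^2+x_2^2+x_3^2-2x_1x_2-2x_2x_3-2x_3x_1=(x_1+x_2-x_3)^2-4x_1x_2
$$
and the polynomial $\cQ(r;b):=\fq(f_1,f_2,f_3)=\fq(r)b^2+\dots$, quadratic in $b$. We use three elementary facts.
\begin{itemize}
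\item[(q1)] $\fq(x)=0$ if and only if $\sqrt{x_1}\pm\sqrt{x_2}\pm\sqrt{x_3}=0$ for some signs. If the $x_j$ are the sides of a triangle, then $\fq(x)<0$.
\item[(q2)] At a real zero of $\fq$, all the products $x_ix_j$ are nonnegative.
\item[(q3)] If $r\in(\C\setminus\{0\})^3$ and $\cQ(r;\cdot)\equiv0$, then $r_1^2=r_2^2=r_3^2$. Indeed $\fq$ is nondegenerate, so it vanishes on no plane, and $(r_j^3)$ must be parallel to $(r_j)$.
\end{itemize}

The product $P_\bT:=\prod_{\pm,\pm}\fq(f_1,\pm f_2,\pm f_3)$ is a quartic form in the $f_j^2$. It therefore belongs to $\Z[t,b]$, with degree at most $12$ and height $O(N^{24})$. Its coefficient of $b^8$ is nonzero by (q1) and (q2). Let $\Pi_\bT$ be its irreducible factor in $\Z[t,b]$ that vanishes on the graph of $b_\bT$.

By Gelfond's lemma \cite[\S1.6]{BG}, a factor of an integer polynomial has height at most a constant, depending on the degree, times the height of the polynomial. Hence $\Pi_\bT$ has height $O(N^{24})$, and \eqref{germ} gives
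\begin{equation}\label{Pi}
|\Pi_\bT(\lambda,\beta)|\lesssim N^{25-\tau}.
\end{equation}

\begin{lemma}{\bf (The curve determines the triad)}\label{lem:rigid}
If $\bT,\bT'$ are thick and $\Pi_\bT=\pm\Pi_{\bT'}$, then $\bT$ and $\bT'$ are equivalent.
\end{lemma}

\begin{proof}
We must show that the unordered triples of functions $\{r_j\}$ and $\{r_j'\}$ coincide.

\smallskip\noindent{\bf Step 1. The germs agree.}
The polynomial $P_\bT$ vanishes on the graph of $b_{\bT'}$, where $f_1>f_2,f_3>0$. By (q2) and (q1), $\phi_\bT$ vanishes there. As $\phi_\bT$ is strictly monotone in $b$, we get $b_\bT=b_{\bT'}$.

\smallskip\noindent{\bf Step 2. The slopes agree up to sign.}
The slopes of the $k_j$ are distinct, so at most two of the $r_j$ are proportional. There are three types:
\begin{itemize}
\item[I.] no two of the $r_j$ are proportional;
\item[II.] $\{r_j\}=\{x,y,\rho y\}$, with $0<\rho<1$ constant and $x/y$ nonconstant;
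\item[III.] $(r_1,r_2,r_3)=(x,y,y)$, with $x/y$ nonconstant.
\end{itemize}
Let $\mathcal K$ be the field of real meromorphic functions on $(0,\infty)$ generated over $\R(t)$ by all the $r_j$ and $r_j'$. It is Galois over $\R(t)$, and its automorphisms change the signs of the generators. Let $K_\bT\subset\mathcal K$ be generated over $\R(t)$ by the ratios $r_i/r_j$. Let $R$ be the monic minimal polynomial of $b_\bT$ over $\mathcal K$. We claim that
\begin{equation}\label{R}
R=\frac{\cQ(r;b)}{\fq(r)}\ \text{ in types I and II},\qquad R=b-\frac{x^3-4y^3}{4y-x}\ \text{ in type III}.
\end{equation}

Type III is just the equation $f_1=4f_2$. In the other types, suppose that $\cQ(r;\cdot)$ has a root in $\mathcal K$. Then each of its conjugates has a real root for almost every $t>0$. However, where $r_i<r_j<r_l$, the polynomial $\fq(f_i,-f_j,f_l)$ has no real root. Indeed (q2) would force first $b=-r_j^2$ and then $f_if_l\ge0$, which is false.

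In type I this polynomial is a conjugate of $\cQ$ for every $j$, which gives a contradiction. In type II it is a conjugate for $r_j=x$. In that type the pairs $(m_j,n_j)$ are, up to signs, $(m,n)$, $\rho(m,n)$ and $((1\pm\rho)m,(1\mp\rho)n)$, with $mn\ne0$. So $x/y$ takes every value in $(1-\rho,1+\rho)$, and $\rho y<x<y$ on some interval. This proves \eqref{R}.

By \eqref{R}, the coefficients of $R$ lie in $K_\bT$. Conversely, an automorphism fixing $R$ maps $\cQ(r;\cdot)$ to a polynomial vanishing at $b_\bT$. By (q2) it multiplies the three $r_j$ by the same sign, so it fixes $K_\bT$. Hence the coefficients of $R$ generate $K_\bT$, and $K_\bT=K_{\bT'}$ by Step 1.

The branch points of $K_\bT$ are the numbers $-m_j^2/n_j^2\in\R\cup\{\infty\}$. Thus $\{r_j\}$ and $\{r'_j\}$ contain the same functions up to constant factors. The number of branch points and the degree of $R$ determine the type, so $\bT$ and $\bT'$ have the same type.

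\smallskip\noindent{\bf Step 3. Type I.}
After relabelling, $r_j'=c_jr_j$ with $c_j>0$, and $\alpha_1r_1^2+\alpha_2r_2^2=r_3^2$ with $\alpha_1,\alpha_2>0$. By \eqref{R},
$$
\fq(r')\,\cQ(r;b)=\fq(r)\,\cQ(r';b).
$$
Each coefficient in $b$ is homogeneous in $r$. So this identity holds on the whole irreducible complex cone $\alpha_1r_1^2+\alpha_2r_2^2=r_3^2$.

The quartic $\alpha_1z^4+\alpha_2(1-z)^4-1$ has positive second derivative on $\R$, so it has a non-real root $z$. The point $r=(z^2,(1-z)^2,1)$ lies on the cone, and $\fq(r)=0$ there. Since $z^4=(1-z)^4=1$ is impossible, (q3) gives $\cQ(r;\cdot)\not\equiv0$. Hence $\fq(r')=0$, that is,
$$
\sqrt{c_1}\,z\pm\sqrt{c_2}\,(1-z)\pm\sqrt{c_3}=0 .
$$
As $z\notin\R$, the $c_j$ have a common value $c$. The set of roots of $R$ is then invariant under multiplication by $c^2$. The roots are not both zero, because for real $t>0$ we have $\fq(r)<0\le\cQ(r;-r_3^2)$. Therefore $c=1$.

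\smallskip\noindent{\bf Step 4. Types II and III.}
By homogeneity we may treat $x,y$ as independent variables. In type II,
$$
R|_{y=0}=(b+x^2)^2,\qquad R|_{x=0}=\big(b+(1+\rho+\rho^2)y^2\big)^2,
$$
and, by (q1) and (q3), the poles of $R$ are exactly $x/y=(1\pm\sqrt\rho)^2$. The triple $\{r_j'\}$ is either $\{cx,c'y,c'\rho'y\}$ or $\{cy,c'x,c'\rho'x\}$. In both cases the ratio of the two poles gives $\rho'=\rho$.

In the first case the two restrictions give $c=c'=1$, as wanted. In the second case they give $c/c'=1+\rho+\rho^2>1$, while the poles give $c/c'=(1-\rho)^2<1$. So the second case does not occur.

In type III the triple $(r_j')$ is $(cx,c'y,c'y)$ or $(cy,c'x,c'x)$. The restrictions of $R$ to $x=0$ and to $y=0$ give $c=c'=1$. The pole $x=4y$ then rules out the second case.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:thick}}]
Assume (A), and let $\bT,\bT'$ be inequivalent. By Lemma \ref{lem:rigid}, $\Pi_\bT$ and $\Pi_{\bT'}$ are coprime. Their resultants with respect to $b$ and to $t$ are nonzero polynomials $P_1\in\Z[t]$, $P_2\in\Z[b]$ of degree at most $12^2$. (Should one of $\Pi_\bT,\Pi_{\bT'}$ not depend on $t$, we take it as $P_2$.) Each $P_i$ has the form $U\Pi_\bT+U'\Pi_{\bT'}$, where $U,U'$ have bounded degree and height $O(N^{C})$, with $C$ absolute. Enlarging $C$, the $P_i$ have height $O(N^C)$, and by \eqref{Pi}
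$$
|P_1(\lambda)|+|P_2(\beta)|\lesssim N^{C-\tau}.
$$
For $\tau>C(1+\tau_0)$ and $N_0$ large this contradicts (A).

In cases (B) and (C) we show that there is no thick triad. The algebraic number $\phi_\bT(\lambda,\beta)$ has bounded degree and denominator, and its conjugates are $O(N^{3/2})$. Taking its norm, we see that \eqref{deep} with $\tau$ large forces it to vanish. With $\omega_j:=\sqrt{f_j(\lambda,\beta)}$, this means $\omega_1=\omega_2+\omega_3$.

In case (C), $\omega_j=r_j^{3/2}$ and the $r_j^2$ are rational. Positive real radicals with pairwise irrational ratios are linearly independent over $\Q$ \cite{Bes}. So the ratios $\omega_j/\omega_1$ are rational, and then so are the numbers $(r_j/r_1)^{1/2}$. They solve $X^3+Y^3=1$ in positive rationals, which is impossible.

In case (B), apply an automorphism of $\overline\Q$ that fixes $\lambda$ and sends $\beta$ to $\beta'\ne\beta$. Since $\omega_j^4=r_j^2(r_j^2+\beta)^2$, we get $\omega_1'=\zeta_2\omega_2'+\zeta_3\omega_3'$, where $\zeta_j^4=1$ and, as $N\to\infty$,
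$$
\omega_j':=r_j^{3/2}(1+\beta'r_j^{-2})^{1/2}=\omega_j+\tfrac12(\beta'-\beta)r_j^{-1/2}(1+o(1)).
$$
Thus $(1-\zeta_2)\omega_2+(1-\zeta_3)\omega_3=o(1)$, and taking real parts gives $\zeta_2=\zeta_3=1$. Subtracting the two relations now yields $r_2^{-1/2}+r_3^{-1/2}-r_1^{-1/2}=o(r_3^{-1/2})$. This is false, because $r_1\ge r_2$.
\end{proof}

\subsection{A weight conserved by the resonances}

\begin{proposition}{\bf (Adapted weight)}\label{prop:weight}
There is $c>0$ such that, for every $M\ge1$, there is a weight $w=w_0+w_1$ on $\Gamma$ with the following properties, uniformly in $M$:
\begin{itemize}
\item[$(i)$] $w_0$ is constant on each cluster, and $w_0(k)\sim\min(|k|,M)^{2s}$;
\item[$(ii)$] $|w_1(k)|\lesssim|k|^{5s/3}$;
\item[$(iii)$] $[w](\bk)=0$ for every cubic index with $|[\Omega](\bk)|<cN_1^{-\tau}$.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:thick} we may enlarge $N_0$ so that no thick triad has size in $[N_0,2N_0]$. All the weights below are invariant under reflections.

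\smallskip\noindent{\bf Step 1. The main part.}
Let $\tilde w(k)$ be the minimum of $\min(|k'|,M)^{2s}$ over the cluster of $k$. By Lemma \ref{lem:cl} it satisfies $(i)$. For a thick triad, let $\mathcal C$ be the union of the clusters of the points $\simeq k_1$. If $k_2\notin\mathcal C$, set $w_0:=\tilde w(k_2)+\tilde w(k_3)$ on $\mathcal C$. At all remaining points set $w_0:=\tilde w$.

The set $\mathcal C$ does not contain $k_3$. By Proposition \ref{prop:thick}, it meets neither the vectors nor the set $\mathcal C$ of an inequivalent thick triad. So $w_0$ is well defined and satisfies $(i)$. On every exceptional triad,
\begin{equation}\label{defect}
|w_0(k_1)-w_0(k_2)-w_0(k_3)|\lesssim N^{5s/3}.
\end{equation}
Indeed, the left side vanishes for a thick triad with $k_2\notin\mathcal C$. In all other cases $k_2$ lies in the cluster of a point $\simeq k_1$. Then $w_0(k_1)=w_0(k_2)$ and $|k_1|-|k_2|\lesssim N^{3/4}$. The latter gives $\Omega(k_3)\lesssim N^{5/4}$, that is, $|k_3|\lesssim N^{5/6}$, and \eqref{defect} follows.

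\smallskip\noindent{\bf Step 2. A triangular system.}
List the classes of exceptional triads by increasing size, with thick before thin at equal size. Call a thin triad \emph{special} if its first vector is also the first vector of a thick triad. The \emph{pivot} of a triad is $k_2$ if the triad is special, and $k_1$ otherwise. Every pivot has modulus at least $N_0$, and this modulus differs from those of the other two vectors of its triad. We claim that, up to $\simeq$, a pivot occurs in no earlier triad.

A pivot $k_1$ could occur earlier only as the first vector of a triad of the same size. For a thick triad this is excluded by Proposition \ref{prop:thick}. For a thin triad that is not special, it is excluded by Lemma \ref{lem:thin}.

Now let $(k_1,k_2',k_3')$ be special and $(k_1,k_2,k_3)$ be thick. As $|k_2'|=N(1-o(1))$, Lemma \ref{lem:thin} shows that $k_2'$ occurs in no earlier thin triad. By Proposition \ref{prop:thick}, the only remaining possibility is $k_2'\simeq k_2$. In that case $\Omega(k_3)=\Omega(k_3')+O(N^{-\tau})$, so $|k_3|\le2N^{1/10}$. Lemma \ref{lem:thin} then makes the two triads equal, which is absurd. The claim is proved.

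Set $w_1:=-w_0$ for $|k|<N_0$, and $w_1:=0$ at the other points that are not $\simeq$ to a pivot. Going through the list, define $w_1$ at each pivot by the equation
\begin{equation}\label{add}
w(k_1)=w(k_2)+w(k_3).
\end{equation}
By the claim, \eqref{add} then holds on all exceptional triads. It also holds on the triads of size less than $N_0$, where $w=0$.

Order a cubic index by decreasing modulus. Unless $\sigma_2=\sigma_3=-\sigma_1$, we have $|[\Omega](\bk)|\ge\min_\Gamma\Omega$. In the remaining case $(k_1,k_2,k_3)$ is a triad. This gives $(iii)$ for $c$ small.

\smallskip\noindent{\bf Step 3. The size of $w_1$.}
Equation \eqref{add} expresses $w_1$ at a pivot through the defect \eqref{defect} and the values of $w_1$ at the other two vectors. When one of these is a pivot, and is not the third vector of the thin triad at hand, substitute its equation, and so on.

In a chain of substitutions, two thin triads are never consecutive, by Lemma \ref{lem:thin}. Two thick triads are neither consecutive nor separated by a single thin one, by Proposition \ref{prop:thick}. So each chain has at most three triads. Hence $W(R):=\max_{|k|\le R}|w_1(k)|$ satisfies
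$$
W(R)\lesssim R^{5s/3}+W\big((2R)^{1/10}\big)\qquad(R\ge N_0).
$$
On bounded intervals $W$ is bounded uniformly in $M$, and $(ii)$ follows by induction.
\end{proof}

\section{Birkhoff normal form and quadratic life span}\label{sec:BNF}

\subsection{An almost conserved quantity for the low frequencies}

We use the normal form only as an identity between formal series, so no change of variables has to be estimated. Write ${\rm ad}_\chi:=\{\chi,\cdot\}$ and $d_q:=\frac34(q-2)$.

\begin{lemma}{\bf (Formal normal form)}\label{lem:NF}
For $3\le q\le12$ there are $\chi_q\in\cP_q^{d_q}$ and $Z_q\in\cP_q^{d_q+1/4}$, with $Z_q$ supported on the indices $|[\Omega](\bk)|\le N_1^{1/4}$, such that $\chi:=\sum\chi_q$ satisfies
$$
e^{{\rm ad}_\chi}H=H^{(2)}+Z_3+\dots+Z_{12}+\text{terms of degree}\ge13 .
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:H}, $H^{(q)}\in\cP_q^{d_q+1/4}$ for all $q\ge3$. The part of degree $q$ of $e^{{\rm ad}_\chi}H$ is $\{\chi_q,H^{(2)}\}+K_q$. Here $K_q$ is obtained by applying operators ${\rm ad}_{\chi_j}$, $j<q$, to the polynomials $H^{(j)}$, $3\le j\le q$, and $\{\chi_j,H^{(2)}\}=Z_j-K_j$, $j<q$. Since $d_{q+q'-2}=d_q+d_{q'}$, induction and Lemma \ref{lem:poly} give $K_q\in\cP_q^{d_q+1/4}$.

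Let $Z_q$ be the part of $K_q$ with $|[\Omega](\bk)|\le N_1^{1/4}$. On the other indices set $\chi_{q,\bk}:=\ii K_{q,\bk}/[\Omega](\bk)$. The conclusion follows from \eqref{brQ}.
\end{proof}

\begin{proposition}{\bf (Low frequencies)}\label{prop:low}
Let $w$ be the weight of Proposition \ref{prop:weight} with $M=\delta^{-1}$. There is a function $E_{\rm low}(t)$ such that
$$
|E_{\rm low}(t)-Q_w(u(t))|\lesssim\delta^{9/4},\qquad|E_{\rm low}(t)-E_{\rm low}(0)|\lesssim\delta^4t .
$$
\end{proposition}

\begin{proof}
Let $J=J_2+\dots+J_{12}$ be the part of degree at most $12$ of $e^{-{\rm ad}_\chi}Q_w$, so that $J_2=Q_w$. For $0\le a\le s/3$ we have $|w(k)|\lesssim\delta^{-a}|k|^{2s-a}$. Taking $a=d_q$ and $a=d_q+\frac32$ gives, for $q\ge3$,
\begin{equation}\label{Jq}
J_q\in\delta^{-d_q}\cP_q^{2s},\qquad J_q\in\delta^{-d_q-\frac32}\cP_q^{2s-\frac32}.
\end{equation}
In particular $|J_q(u)|\lesssim\delta^{q-d_q}\le\delta^{9/4}$ for $q\ge3$. Along the solution,
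$$
\frac d{dt}J(u)=\{J,H\}_{\le12}(u)+\sum_{q=2}^{12}dJ_q(u)[X_{\ge15-q}(u)],
$$
where the subscript denotes truncation in degree. By \eqref{tail}, \eqref{Jq} and the bound on $w$, the $q$-th term of the sum is $O(\delta^{13-d_q-3/2})$. This is $O(\delta^4)$, because $d_q\le\frac{15}2$.

Since $e^{{\rm ad}_\chi}$ preserves brackets and $\{Q_w,H^{(2)}\}=0$,
\begin{equation}\label{JH}
\{J,H\}_{\le12}=\Big(e^{-{\rm ad}_\chi}\sum_{q=3}^{12}Y_q\Big)_{\le12},\qquad Y_q:=\{Q_w,Z_q\}.
\end{equation}
Let $\bk$ be in the support of $Z_q$. Suppose first that $N_1$ is large and $N_3\le\frac1{10}N_1^{1/10}$. Then the two highest modes carry opposite signs and are equal or linked. Their contributions to $[w_0](\bk)$ cancel, so $|[w](\bk)|\lesssim N_1^{5s/3}$. In the opposite case $N_1\lesssim N_3^{10}$. In both cases, for $a:=\tau+16\le s/3$,
$$
|[w](\bk)|\lesssim N_1^{2s-a}N_3^{10a}.
$$
Hence $Y_q\in\cP_q^{2s-\tau-8}$, with $\nu$ independent of $s$ and constants independent of $\delta$. The brackets with $\chi$ in \eqref{JH} raise the order by less than $8$. By Lemma \ref{lem:poly} we conclude that
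$$
\frac d{dt}J(u)=Y_3(u)+O(\delta^4).
$$

By Proposition \ref{prop:weight}$(iii)$, $|[\Omega](\bk)|\ge cN_1^{-\tau}$ on the support of $Y_3$. So $F_\bk:=Y_{3,\bk}/(\ii[\Omega](\bk))$ defines a polynomial $F\in\cP_3^{2s-8}$, and
$$
\frac d{dt}F(u)=Y_3(u)+dF(u)[X_{\ge3}(u)]=Y_3(u)+O(\delta^4).
$$
We take $E_{\rm low}:=J(u)-F(u)$.
\end{proof}

\subsection{Energy estimate and proof of the main theorems}

\begin{proof}[{\bf Proof of Theorem \ref{thm:EE}}]
By Propositions \ref{prop:high} and \ref{prop:weight}, $\mathsf m(k)+w_0(k)\sim|k|^{2s}$ and $|w_1(k)|\lesssim|k|^{5s/3}$, uniformly in $\delta$. Hence $\mathsf m+w\sim|k|^{2s}$ outside a fixed finite set. For a large constant $C_1$, independent of $\delta$, we therefore have
$$
\mathsf m(k)+w(k)+C_1\Omega(k)\sim|k|^{2s}\qquad\text{for all }k\in\Gamma .
$$
The Hamiltonian is conserved and equals $Q_\Omega(u)+O(\delta^3)$. By Propositions \ref{prop:high} and \ref{prop:low}, the function $E_{\rm high}+E_{\rm low}+C_1H$ equals $Q_{\mathsf m+w+C_1\Omega}(u)+O(\delta^{9/4})$, and it changes by $O(\delta^4t)$ on $[0,t]$. This is \eqref{EE}. All the lower bounds imposed on $s$ depend only on $\tau$.
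\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
As in \cite{BFF,IP,FMM}, we use the periodic form of the local theory \cite{ABZ,Lan}: for $s$ large, every datum in a small ball of $\mathcal Y^s$ has a unique solution, continuous with values in $\mathcal Y^s$, on a time interval that depends only on the ball.

Let $C\ge1$ be the constant in \eqref{EE} and put $\delta:=\sqrt{8C}\,\e$. Take $\e_0$ so small that $\delta\le\delta_0$, that $C\delta^{1/4}\le\frac18$, and that the local theory applies to data of norm $\delta$. As long as the norm of the solution stays below $\delta$ and $t\le(8C\delta^2)^{-1}$, estimate \eqref{EE} gives
$$
\|(\eta,\psi)(t)\|_{\mathcal Y^s}^2\le\tfrac38\delta^2 .
$$
By continuity and local existence, the solution extends with this bound up to $t=(8C\e)^{-2}$. Negative times follow from the symmetry $(\eta,\psi)(t)\mapsto(\eta,-\psi)(-t)$.

Finally, if $\lambda=L^{-2}$ is Diophantine, then (A) holds for every $\beta$ with the same $\tau_0$. So the result holds for all $(\kappa,g,h)$, and $\tau$ and $s_0$ depend only on $L$.
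\end{proof}

\end{document}
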